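\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defn*}{Definition}

\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{The Minimal Spanning Forest in 3 Dimensions is a Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the minimal spanning forest of the simple cubic lattice is almost surely a single tree, as conjectured by Newman and Stein. More precisely, the invasion percolation processes started from all the vertices of a box of radius $r$ pass through one common edge before they reach radius $R$, except with probability $O((r/R)^{\alpha})$. The proof calibrates invasion percolation against a block crossing test of the kind used by Ball to find confidence intervals for the critical threshold. It builds on a recent inequality of Feng and on recent estimates of Guo, Li and Zeng at the critical point.
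\end{abstract}

\section{Introduction}

Give each edge $e$ of $\Z^3$ an independent label $X_e$, uniform on $[0,1]$, and call $e$ \emph{$p$-open} if $X_e\le p$. The $p$-open edges form the bond percolation model with parameter $p$, whose law we write $\Prb_p$. It has an infinite cluster when $p$ is above the critical threshold $p_c$, and none when $p$ is below it (see Grimmett \cite{GG}).

The value of $p_c$ is not known. Ball \cite{Ball} obtained the rigorous confidence interval $[0.2485,0.2490]$ by fixing $p$ and testing for connections in a large block. A second approach, which gives precise heuristic estimates (e.g.\ Mertens and Moore \cite{MM}), fixes no value of $p$ and lets a growing cluster find the threshold by itself. The \emph{invasion} from a vertex $x$ starts with $x_0=x$. At step $j$ it takes the edge of smallest label among those with exactly one end in $\{x_0,\dots,x_{j-1}\}$, and calls the other end $x_j$. The edges taken form the \emph{invasion tree} of $x$. The union of all the invasion trees is the \emph{minimal spanning forest}, the infinite volume version of the spanning tree of least total weight (see Alexander \cite{Alex} and Lyons, Peres and Schramm \cite{LPS}).

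The basic question about this forest is whether it is connected or, equivalently, whether the invasion eventually forgets where it started. Newman and Stein \cite{NS1,NS2} conjectured that it is connected in dimensions below eight and disconnected above (see also \cite[Question 6.8]{LPS}). Jackson and Read \cite{JR} later argued that the change occurs at dimension six. Connectedness was proved for $\Z^2$ by Chayes, Chayes and Newman \cite{CCN} and Alexander and Molchanov \cite{AM}, and for slabs of fixed thickness by Newman, Tassion and Wu \cite{NTW}. The forest has very recently been shown to be disconnected in high dimensions \cite{HD}. To our knowledge, connectedness was not known for $\Z^d$ with any $d\ge3$.

In Section~2 we recall the planar argument and state the results that we quote. In Section~3 we show that one block test controls the supercritical phase on the scale of that block, and in Section~4 we apply this to prove:

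\begin{thm}\label{T1}
The minimal spanning forest of $\Z^3$ is almost surely a single tree.
\end{thm}

In fact we prove a quantitative statement. Write $\La_n=\{-n,\dots,n\}^3$ and $\partial\La_n=\La_n\setminus\La_{n-1}$. Let $\cT(r,R)$ be the event that the invasion trees of all the vertices of $\La_r$, each stopped when it first reaches $\partial\La_R$, have an edge in common.

\begin{thm}\label{T2}
There are constants $\alpha>0$ and $C$ such that, for all $1\le r\le R$,
\[
\Prb(\cT(r,R))\ge 1-C(r/R)^{\alpha}.
\]
\end{thm}

Thus the path in the tree between $x$ and $y$ has diameter more than $\lambda|x-y|$ with probability $O(\lambda^{-\alpha})$. By \cite[Proposition 3.4]{LPS}, Theorem~\ref{T1} also implies that any two invasion trees in $\Z^3$ differ in only finitely many edges. By \cite{NS1,NS2}, it implies that the highly disordered spin glass of Newman and Stein has a single pair of ground states in three dimensions.

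Apart from textbook results, the proof quotes two recent preprints, by Feng \cite{Feng} and by Guo, Li and Zeng \cite{GLZ}. The second takes one of its own ingredients from a companion paper, which it lists as in preparation. We use its main theorem as stated there, and only to obtain (\ref{bcrit}) and Lemma~\ref{Lglue}.

In Section~5 we discuss other dimensions.

\section{The planar argument and its replacements}

In two dimensions, any two vertices are almost surely surrounded by a $p_c$-open circuit, and both invasions must touch it. Each invasion must later take an edge with label above $p_c$, and before doing so it swallows the whole circuit. Hence the two invasions meet.

In three dimensions a circuit traps nothing. We instead force the invasions through a single edge. Once an invasion has reached an infinite $q$-open cluster it takes only $q$-open edges. So it suffices to find a level $q$ and a radius $n$ such that:
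\begin{enumerate}
\item The invasions are likely to reach an infinite $q$-open cluster inside $\La_n$.
\item With probability bounded below, there is no $q$-open path from $\La_{2n}$ to $\partial\La_{4n}$.
\end{enumerate}
Condition 2 will be used to produce a bottleneck. It requires $q$ to be close to $p_c$, while condition 1 requires the opposite, and the work lies in meeting both at once. Estimates at $p_c$ do not suffice for this, since the invasion is steered by the labels above $p_c$. Comparing the invasion with a sequence of slightly supercritical levels is an idea from the planar theory (see J\'arai \cite{Jarai}), where circuits again do the work.

We write $|x|$ for the $\ell^\infty$ norm, measure diameters in this norm, and put $\La_n(x)=x+\La_n$. A \emph{connected set} is a non-empty set of vertices that induces a connected subgraph, whatever the states of its edges. We write `$S\lr T$ in $U$' if an open path with all its vertices in $U$, possibly of length zero, joins $S$ to $T$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. We use the Harris and BK inequalities \cite{GG} freely.

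Two geometric facts will be used repeatedly. For $m\le n$, the box $\La_n$ is covered by the at most $(3n/m)^3$ boxes $\La_m(z)$ with $z\in m\Z^3\cap\La_n$. Also, a connected set of diameter at least $4m$ that meets $\La_m(z)$ must meet $\partial\La_{2m}(z)$.

The first result that we quote grew out of the gluing inequality conjectured by Kozma and Nitzan \cite{KN}.

\begin{thm}[Feng {\cite[Theorem 2]{Feng}}]\label{TF}
Let the edges of a finite graph be open independently, with arbitrary probabilities in $[0,1]$. Let $S$ be a connected set, and let $A$ and $T$ be sets of vertices. Suppose that $\Prb(S^*\nlr T)\le u$ for every connected set $S^*\supseteq S$ that meets $A$. Then
\[
\Prb(S\lr A,\ S\nlr T)\le u^{1/3}\,\Prb(S\lr A).
\]
In particular, $\Prb(S\lr T)\ge\frac{1-u}{3}\,\Prb(S\lr A)$.
\end{thm}

Feng states this when $S$ is a single vertex, with $S^*$ ranging over the paths from $S$ to $A$. The form above follows by contracting $S$ to a vertex, the case where $S$ meets $A$ being trivial. The last statement follows from $1-u^{1/3}\ge(1-u)/3$. Since the probabilities $0$ and $1$ are allowed, we may apply the theorem after conditioning on the states of some of the edges.

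The second result is specific to $\Z^3$. Put $\pi(n)=\Prb_{p_c}(0\lr\partial\La_n)$ and $W(r,R)=\Prb_{p_c}(\La_r\lr\partial\La_R)$.

\begin{thm}[Guo, Li and Zeng {\cite[Theorem 1.1]{GLZ}}]\label{TG}
There are constants $0<\kappa\le a<1$ and $K_0$ such that, for $1\le r\le R$ and $x\ne0$,
\[
\frac{\pi(R)}{\pi(r)}\ge c\Big(\frac rR\Big)^{a},\qquad
W(r,R)\le C\,\frac{\pi(R)}{\pi(r)},\qquad
W(r,R)\le C\Big(\frac rR\Big)^{\kappa},
\]
\[
\Prb_{p_c}(0\lr x\text{ in }\La_{K_0|x|})\ge c\,\pi(|x|)^2 .
\]
\end{thm}

\section{Gaining control of the supercritical phase from one block}

Ball \cite{Ball} shows that $p<p_c$ if a block is unlikely to contain open paths from its centre to its surface. We use a simplified form of his event, and ask what follows when it is very likely.

\begin{defn*}
Let $b_p(n)=\Prb_p(\La_n\nlr\partial\La_{2n})$. With $B=\lceil4K_0\rceil+3$, let
\[
v_p(r)=\max\ \Prb_p(S\nlr S'\text{ in }\La_{Br}),
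\]
where the maximum is over all pairs of connected sets $S$ and $S'$ each of which meets both $\La_r$ and $\partial\La_{2r}$.
\end{defn*}

Covering $\La_n$ by boxes of radius $m$ and applying Harris's inequality gives
\begin{equation}\label{cover}
b_p(n)\ge\Prb_p(\La_m\nlr\partial\La_R)^{(3n/m)^3}\qquad(1\le m\le R\le n).
\end{equation}
Take $p=p_c$ and $R=n$, and let $m$ be a small fixed multiple of $n$. Then $W(m,n)\le1/2$ by Theorem~\ref{TG}. Bounded values of $n$ cause no difficulty, and so
\begin{equation}\label{bcrit}
\inf_{n\ge1}b_{p_c}(n)>0 .
\end{equation}

The next lemma is a second moment estimate along paths, of the kind used in \cite{Feng,GLZ}. Its conclusion is monotone in $p$, which lets us carry information from $p_c$ into the supercritical phase.

\begin{lem}\label{Lglue}
There is $g>0$ such that $v_p(r)\le1-g$ for all $r\ge1$ and $p\ge p_c$.
\end{lem}

\begin{proof}
We may assume that $p=p_c$ and that $r$ is large. Choose $w_i\in S$ with $|w_i|=i$ for each integer $i\in[r,5r/4]$, and $w'_j\in S'$ with $|w'_j|=j$ for each integer $j\in[7r/4,2r]$. Let $Y$ count the pairs $(i,j)$ with $w_i\lr w'_j$ in $\La_{Br}$. Since $r/2\le|w_i-w'_j|\le4r$, Theorem~\ref{TG} gives $\E Y\ge cr^2\pi(r)^2$.

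Put $\rho=\lfloor r/5\rfloor$ and let $E(w)$ be the event $\{w\lr\partial\La_\rho(w)\}$. We claim that
\begin{equation}\label{pair}
\Prb(E(w_i)\cap E(w_k))\le C\pi(r)\pi(|i-k|).
\end{equation}
Let $d=|w_i-w_k|$, so that $d\ge|i-k|$. If $d<3$ the probability is at most $\pi(\rho)$. If $d\ge\rho/4$ it is at most $\pi(\lfloor\rho/12\rfloor)^2$, by considering two disjoint boxes. Otherwise it is at most $\pi(\lfloor d/3\rfloor)^2W(2d,\rho)$, by considering two disjoint boxes and an annulus around them. In each case Theorem~\ref{TG} gives (\ref{pair}). The same bound holds for the $w'_j$.

If $w_i\lr w'_j$ then $E(w_i)$ and $E(w'_j)$ both hold. The family of events $E(w_i)$ is independent of the family $E(w'_j)$. Since $a<1$ we have $\sum_{j=0}^r\pi(j)\le Cr\pi(r)$, and hence $\E Y^2\le C(r^2\pi(r)^2)^2$. Therefore $\Prb(Y>0)\ge(\E Y)^2/\E Y^2\ge c$.
\end{proof}

Feng's inequality lets us pass a connection along a chain of boxes, with errors that merely add up.

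\begin{lem}\label{Lchain}
Let $z_0,\dots,z_k$ satisfy $|z_j-z_{j-1}|\le r$, and let $U=\bigcup_j\La_{(B+1)r}(z_j)$. If $S\ni z_0$ and $S'\ni z_k$ are connected sets of diameter at least $4r$, then
\begin{align*}
\Prb_p(S\nlr S'\text{ in }U)&\le(k+1)\,v_p(r)^{1/3},\\
\Prb_p(S\lr S'\text{ in }U)&\ge\big((1-v_p(r))/3\big)^{k+1}.
\end{align*}
\end{lem}

\begin{proof}
Replace $S$ by the component of $z_0$ in $S\cap\La_{4r}(z_0)$. This lies in $U$ and still has diameter at least $4r$. Put $A_j=\La_r(z_j)$ for $j\le k$, and $A_{k+1}=S'$.

Let $j\le k$, and let $S^*\supseteq S$ be a connected subset of $U$ containing a vertex $y\in A_j$. Then $S^*$ meets both $\La_r(y)$ and $\partial\La_{2r}(y)$. The set $A_{j+1}$ either contains $y$ or also meets both of these sets. For $j<k$ this is because $y\notin A_{j+1}$ implies $r<|y-z_{j+1}|\le2r$, and for $j=k$ it is because $z_k\in S'$. As $\La_{Br}(y)\subseteq U$, we get $\Prb_p(S^*\nlr A_{j+1}\text{ in }U)\le v_p(r)$.

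Now apply Theorem~\ref{TF} in $U$ with $A=A_j$ and $T=A_{j+1}\cap U$, for each $j$. Since $S$ meets $A_0$, adding the first bounds and multiplying the second gives the result.
\end{proof}

\begin{cor}\label{Cshell}
There are constants $g_1,\beta>0$, $C_1\ge1$ and an integer $M\ge2$ such that the following hold for all $p\ge p_c$ and all connected sets $S$ and $S'$.
\begin{enumerate}
\item[(i)] If $\rho\ge4(B+1)$ and each set meets both $\La_\rho$ and $\partial\La_{2\rho}$, then
$\Prb_p(S\lr S'\text{ in }\La_{2\rho}\setminus\La_\rho)\ge g_1$.
\item[(ii)] If $1\le r\le R$ and each set meets both $\La_r$ and $\partial\La_R$, then
$\Prb_p(S\nlr S'\text{ in }\La_R)\le C(r/R)^\beta$.
\item[(iii)] $v_p(Mr)\le C_1v_p(r)^2$ for all $r\ge1$.
\end{enumerate}
\end{cor}

\begin{proof}
Any two vertices of $\partial\La_m$ are joined within $\partial\La_m$ by a path of length at most $10m$. So if $S$ and $S'$ meet $\partial\La_m$ and have diameter at least $4r$, then Lemma~\ref{Lchain} applies with $k\le\lceil10m/r\rceil$, and with $U$ inside the shell of vertices whose norm is within $(B+1)r$ of $m$.

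For (i), take $m=\lfloor3\rho/2\rfloor$ and $r=\lfloor\rho/(4B+4)\rfloor$. Then $k$ is bounded, and we use Lemma~\ref{Lglue}. Part (ii) follows by applying (i) in disjoint annuli, with $\rho=r,2r,4r,\dots$.

For (iii), let $M=6(2B+3)$, and let each of $S$ and $S'$ meet both $\La_{Mr}$ and $\partial\La_{2Mr}$. The six shells with $m=Mr+i(2B+3)r$, $0\le i\le5$, are disjoint and lie in $\La_{BMr}$. Each fails to join $S$ to $S'$ with probability at most $(20M+1)v_p(r)^{1/3}$, independently of the others.
\end{proof}

From now on we put $\eta=\log2/\log M$.

\begin{thm}\label{Tblock}
There is $\delta>0$ with the following property. If $b_p(n)\le\delta$ for some $n\ge1$, then $p>p_c$ and
\[
v_p(r)\le C\exp\big(-c(r/n)^\eta\big)\qquad\text{for all }r\ge1 .
\]
\end{thm}

\begin{proof}
We take $\delta$ below the infimum in (\ref{bcrit}), which ensures that $p>p_c$. The main step is to show that, if $\delta$ is small enough, then
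\begin{equation}\label{base}
v_p(n)\le1/(eC_1).
\end{equation}
We steer a connection using quarter-faces, following Grimmett and Marstrand \cite{GM} and \cite{KN,Feng}.

Let $L\ge4$ and $L'>L$ be large constants, to be chosen below, and put $\ell=\lfloor n/L\rfloor$ and $m=\lfloor n/L'\rfloor$. Assume for now that $n\ge L'$. A \emph{quarter-face} of $\La_\ell$ is one of the $24$ images of $\{\ell\}\times\{0,\dots,\ell\}^2$ under the symmetries of the cube. They cover $\partial\La_\ell$, so (\ref{cover}) and Harris's inequality show that each quarter-face $F$ satisfies
\[
\Prb_p(\La_m\nlr F\text{ in }\La_\ell)\le\delta',\qquad\text{where }\delta'=\delta^{(m/3n)^3/24}.
\]
Let $S^*$ be a connected set of diameter at least $2\ell$ containing the origin. Apply Theorem~\ref{TF} in $\La_\ell$ with $S=F$, $A=\La_m$ and $T=S^*\cap\La_\ell$. Its hypothesis is supplied by Corollary~\ref{Cshell}(ii), and we obtain
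\begin{equation}\label{face}
\Prb_p(S^*\nlr F\text{ in }\La_\ell)\le\varepsilon_1,\qquad\text{where }\varepsilon_1=\delta'+C(m/\ell)^{\beta/3}.
\end{equation}

Now let $S$ and $S'$ be as in the definition of $v_p(n)$. We may take $S$ to be a path in $\La_{2n}$ from $\La_n$ to $\partial\La_{2n}$. Choose a nearest neighbour path $z_0,\dots,z_k$ in the grid $\ell\Z^3\cap\La_n$, with $k\le6n/\ell$, such that $S$ meets $A_0$ and $S'$ meets $A_k$, where $A_j=\La_\ell(z_j)$.

For $j<k$ and $y\in A_j$, some quarter-face of $\La_\ell(y)$ lies in $A_{j+1}$. Indeed, take the face in the direction $z_{j+1}-z_j$, and on it the quarter that moves the other two coordinates of $y$ towards those of $z_j$. So (\ref{face}) and Theorem~\ref{TF} give
\[
\Prb_p(S\lr A_j,\ S\nlr A_{j+1})\le\varepsilon_1^{1/3},
\]
where connections are taken in $\La_{3n}$. A connected set that contains $S$ and meets $A_k$ also meets $\partial\La_{\lfloor n/2\rfloor}(z_k)$, and so does $S'$. By Corollary~\ref{Cshell}(ii) and Theorem~\ref{TF},
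\[
\Prb_p(S\lr A_k,\ S\nlr S')\le C(\ell/n)^{\beta/3}.
\]
Hence $v_p(n)\le(6n/\ell)\varepsilon_1^{1/3}+C(\ell/n)^{\beta/3}$. Choosing $L$, then $L'$, and then $\delta$, we obtain (\ref{base}) for $n\ge L'$. For $n<L'$ we use $b_p(n)\ge(1-p)^{Cn^3}$ and $v_p(n)\le Cn^3(1-p)$, which give (\ref{base}) once $\delta$ is small enough.

By (\ref{base}) and Corollary~\ref{Cshell}(iii), the radii $r_j=M^jn$ satisfy $C_1v_p(r_j)\le\exp(-2^j)$. Given $r\ge4n$, choose $j$ with $4r_j\le r<4Mr_j$. Lemma~\ref{Lchain}, applied with radius $r_j$ to a chain of at most $8M$ steps in $\La_r$, gives $v_p(r)\le Cv_p(r_j)^{1/3}$. Since $2^j\ge c(r/n)^\eta$, this is the required bound. For $r<4n$ the bound is trivial.
\end{proof}

We fix this $\delta$, and use it to attach a length to each supercritical level.

\begin{defn*}
Let $q_0=1$. For $k\ge1$, let $q_k$ be the least $p$ such that $b_p(2^j)\le\delta$ for some $j\in\{0,\dots,k\}$. We say that a level $s$ \emph{has scale} $2^k$ if $q_{k+1}\le s\le q_k$.
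\end{defn*}

The $q_k$ are non-increasing and exceed $p_c$. If $s$ has scale $t$, then Theorem~\ref{Tblock} gives
\begin{equation}\label{vs}
v_s(r)\le C\exp\big(-c(r/t)^\eta\big)\qquad(r\ge1).
\end{equation}
In the other direction, continuity gives $b_{q_k}(2^k)\ge\delta$ for $k\ge1$, and so $b_s(t)\ge\delta$ unless $t=1$. By the BK inequality, the largest number of vertex-disjoint $s$-open paths from $\La_t$ to $\partial\La_{2t}$ then has mean at most $1/\delta$. If $t=1$ this number is at most $27$. Let $N_s(t,r)$ be the largest number of vertex-disjoint $s$-open paths of diameter at least $4t$ that meet $\La_r$. Covering $\La_r$ by boxes of radius $t$, we get
\begin{equation}\label{count}
\E N_s(t,r)\le C(r/t)^3\qquad\text{if $s$ has scale $t$ and }r\ge t .
\end{equation}

Together, (\ref{vs}) and (\ref{count}) control all the large clusters at once.

\begin{lem}\label{Lfin}
Let $s$ have scale $t$.
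\begin{enumerate}
\item[(i)] If $r\ge t$ and $R\ge12r$, then the probability that some finite $s$-open cluster of the graph $\Z^3\setminus\La_r$ meets both $\partial\La_{r+1}$ and $\partial\La_R$ is at most $C(r/t)^3\exp(-c(R/t)^\eta)$.
\item[(ii)] If $R\ge t$, then the probability that some finite $s$-open cluster of $\Z^3$ of diameter at least $R$ meets $\La_{20R}$ is at most $f(R/t)$, where $f(u)=C\exp(-cu^\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) we may assume that $R$ is large. Condition on the edges in $\La_{6r}$. From each cluster of $\La_{6r}\setminus\La_r$ that joins $\partial\La_{r+1}$ to $\partial\La_{6r}$, choose one vertex $o\in\partial\La_{r+1}$. By (\ref{count}), the expected number of chosen vertices is at most $C(r/t)^3$.

Fix a chosen vertex $o$, and work in the graph $\La_{3R}\setminus\La_r$. Let $S^*$ be a connected set containing $o$ and a vertex $z_0\in\partial\La_R$. Apply Lemma~\ref{Lchain}, with radius $r'=\lfloor R/(4B+4)\rfloor$, to a straight chain running outwards from $z_0$ to the connected set $\partial\La_{2R}$. The chain has bounded length, and its region $U$ lies in $\La_{3R}\setminus\La_{6r}$, where the edges are unconditioned. So $S^*\nlr\partial\La_{2R}$ has conditional probability at most $Cv_s(r')^{1/3}$. By Theorem~\ref{TF} and (\ref{vs}), the conditional probability that the cluster of $o$ meets $\partial\La_R$ but not $\partial\La_{2R}$ is at most $C\exp(-c(R/t)^\eta)$.

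Any cluster as in (i) contains a chosen vertex. Summing over these vertices and over the radii $R,2R,4R,\dots$ proves (i).

For (ii) we may assume that $R\ge24t$. Cover $\La_{20R}$ by at most $(60R/t)^3$ boxes $\La_t(z)$. A finite cluster of diameter at least $R$ that meets $\La_t(z)$ contains a finite cluster of $\Z^3\setminus\La_t(z)$ joining $\partial\La_{t+1}(z)$ to $\partial\La_{\lfloor R/2\rfloor}(z)$. Now apply (i), and absorb the polynomial factor into the exponential.
\end{proof}

\section{Results for the invasion}

Write $\cC(s)$ for the union of the infinite $s$-open clusters. We begin with a standard observation.

\begin{lem}\label{Linv}
Let $x_\tau$ be the first vertex of an invasion to lie in $\cC(s)$. Then every edge taken after step $\tau$ is $s$-open, and joins its new vertex to some $x_i$ with $i\ge\tau$. The same holds with $\cC(s)$ replaced by the set of vertices joined to a set $T$ by $s$-open paths, up to the step at which the invasion reaches $T$.
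\end{lem}

\begin{proof}
If $\tau>0$ then the edge taken at step $\tau$ is not $s$-open, as otherwise its other end would also lie in $\cC(s)$. It had the smallest label available, so no edge leaving $\{x_0,\dots,x_{\tau-1}\}$ is $s$-open. At every later step an $s$-open edge is available, on an open path from $x_\tau$ to infinity (or to $T$). So the edge taken is $s$-open, and it cannot start from $\{x_0,\dots,x_{\tau-1}\}$.
\end{proof}

So, for $s\le s'$, the vertices invaded after reaching $\cC(s')$ and before reaching $\cC(s)$ are connected by $s'$-open edges and avoid $\cC(s)$. We want such sets to be small. We have no useful estimate on how crossing probabilities vary with the level. The next proposition gets around this by noting that different intervals of levels use up disjoint open paths, of which there are few.

\begin{prop}\label{Ptwo}
There is a constant $J$ such that, for each $k\ge0$, the interval $[q_{k+1},q_k]$ can be divided into at most $J$ intervals $[s,s']$ with the following property. For all $n\ge\rho\ge2^k$, the probability that some $s'$-open path of diameter at least $\rho$ meets $\La_n$ and avoids $\cC(s)$ is at most
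\[
C(n/\rho)^3(2^k/\rho)^{10}.
\]
\end{prop}

\begin{proof}
Put $t=2^k$. Let $H_s(R)$ be the set of vertices whose $s$-open cluster has diameter at least $R$. For $s\le s'$ in $[q_{k+1},q_k]$, let $D(s,s',R)$ be the event that some $s'$-open path in $\La_{2R}$ joins $\La_R$ to $\partial\La_{2R}$ and avoids $H_s(R)$. Write $y(s,s',R)$ for its probability. The event depends only on the labels in $\La_{3R}$. Its probability is continuous and non-decreasing in $s'$, and is $0$ when $s'=s$.

We first show that smallness of $y$ propagates to larger scales. Consider a path witnessing $D(s,s',10R)$. If it meets $H_s(R)$, then a finite $s$-open cluster of diameter at least $R$ meets $\La_{20R}$. If not, it contains witnesses for two translates of $D(s,s',R)$, one centred in $R\Z^3\cap\La_{10R}$ and one in $R\Z^3\cap\partial\La_{20R}$. Any two such translates are independent. So, with $C_2=41^6$, Lemma~\ref{Lfin}(ii) gives
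\[
y(s,s',10R)\le C_2\,y(s,s',R)^2+f(R/t)\qquad(R\ge t).
\]
Let $\varepsilon=10^{-10}/(2C_2)$, and fix an integer $K\ge4$ so large that $f(10^jK)\le\frac12\varepsilon10^{-10(j+1)}$ for all $j\ge0$. By induction,
\begin{equation}\label{cascade}
y(s,s',Kt)\le\varepsilon\quad\text{implies}\quad y(s,s',10^jKt)\le\varepsilon10^{-10j}\text{ for all }j\ge0 .
\end{equation}

We now divide the interval. Let $s_0=q_{k+1}$, and let $s_{i+1}$ be the largest $s'\in[s_i,q_k]$ with $y(s_i,s',Kt)\le\varepsilon$. We stop when $s_{i+1}=q_k$. By continuity, $y(s_i,s_{i+1},Kt)=\varepsilon$ whenever $s_{i+1}<q_k$.

A path witnessing $D(s_i,s_{i+1},Kt)$ is $s_{i+1}$-open and has diameter at least $Kt$, so it lies in $H_{s_{i+1}}(Kt)\setminus H_{s_i}(Kt)$. These sets are disjoint for different $i$. Hence the number of $i$ for which $D(s_i,s_{i+1},Kt)$ occurs is at most $N_{q_k}(t,Kt)$. Taking expectations and using (\ref{count}), we see that there are at most $J=1+CK^3/\varepsilon$ intervals.

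Finally, let $[s,s']$ be one of these intervals. The bound in the proposition is trivial if $\rho<4Kt$. Otherwise choose $R=10^jKt$ with $4R\le\rho<40R$. A path of diameter at least $\rho$ that meets $\La_n$ has a subpath in $\La_{2R}(z)$ from $\La_R(z)$ to $\partial\La_{2R}(z)$, for some $z\in R\Z^3\cap\La_n$. If this subpath avoids $\cC(s)$, then either it avoids $H_s(R)$ or it meets a finite $s$-open cluster of diameter at least $R$. So the probability in question is at most $(3n/R)^3\big(y(s,s',R)+f(R/t)\big)$, and (\ref{cascade}) completes the proof.
\end{proof}

We can now establish condition 1 of Section~2. It says that the invasion settles below the level $q_k$, which was defined by block tests of size up to $2^k$, within a distance of order $2^k$.

\begin{prop}\label{Psched}
Let $A$ be a sufficiently large power of two, let $k\ge1$, and put $r=2^k$ and $n=Ar$. There is an event $\cG$ of probability at least $1-CA^{-10}$, depending only on the labels in $\Z^3\setminus\La_r$, on which the invasion from every $x\in\La_r$ reaches $\cC(q_k)$ before it leaves $\La_{3n/4}$.
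\end{prop}

\begin{proof}
For $0\le i<k$ put $\rho_i=\lceil A2^{(k+i)/2}/(40J)\rceil$. We assume that $A\ge40J$, so that $2^i\le\rho_i\le n$ and
\begin{equation}\label{budget}
\sum_{i<k}J(\rho_i+1)\le\frac{3A}{40}\sum_{i<k}2^{(k+i)/2}<\frac n4 .
\end{equation}
Let $\cG$ be the event that the following holds for each $i<k$ and each interval $[s,s']$ in the division of $[q_{i+1},q_i]$. Every $s'$-open path in $\La_n\setminus\La_{n/2}$ of diameter at least $\rho_i$ meets an infinite $s$-open cluster of the graph $\Z^3\setminus\La_r$.

A path that violates this either avoids $\cC(s)$, or meets a finite $s$-open cluster of $\Z^3\setminus\La_r$ that reaches $\partial\La_{r+1}$. In the second case that cluster also meets $\partial\La_{n/2}$. So Proposition~\ref{Ptwo} and Lemma~\ref{Lfin}(i) give, on writing $j=k-i$,
\[
1-\Prb(\cG)\le C\sum_{j\ge1}\Big(2^{3j/2}A^{-10}2^{-5j}+2^{3j}\exp\big(-c(A2^j)^\eta\big)\Big)\le CA^{-10}.
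\]

Suppose that $\cG$ holds, and consider the invasion from some $x\in\La_r$. Let $\tau(s)\le\infty$ be the step at which it first reaches $\cC(s)$, and let
\[
h(s)=\max\Big(n/2,\ \sup_{j\le\tau(s)}|x_j|\Big).
\]
Since $\cC(1)=\Z^3$, we have $h(q_0)=n/2$. We claim that each interval $[s,s']$ in the division of $[q_{i+1},q_i]$ satisfies
\[
h(s)\le h(s')+\rho_i+1,
\]
provided that the right hand side is at most $n$.

By Lemma~\ref{Linv}, the set $\{x_j:\tau(s')\le j<\tau(s)\}$ is connected by $s'$-open edges, and it avoids $\cC(s)$. If the claim failed, this set would contain a vertex of norm at least $h(s')+\rho_i+1$, as well as $x_{\tau(s')}$, which has norm at most $h(s')$. It would then contain an $s'$-open path of diameter at least $\rho_i$ in $\La_n\setminus\La_{n/2}$, contradicting $\cG$.

Applying the claim to each interval in turn, from $q_0$ down to $q_k$, and using (\ref{budget}), we get $h(q_k)\le3n/4$.
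\end{proof}

Fix $A$ large enough that $\Prb(\cG)\ge7/8$ and $A\ge4(B+1)$. Let $\cF_m$ be the $\sigma$-field generated by the labels of the edges with both ends in $\La_m$. An invasion started in $\La_m$ and stopped on reaching $\partial\La_m$ is $\cF_m$-measurable. It remains to produce the bottleneck.

\begin{prop}\label{Pneck}
There is $c_0>0$ such that, for every $r=2^k$ with $k\ge1$, almost surely
\[
\Prb\big(\cT(r,4Ar)\mid\cF_r\big)\ge c_0 .
\]
\end{prop}

\begin{proof}
Put $n=Ar$ and $q=q_k$. In this proof `open' means $q$-open. For $x\in\La_r$, let $a_x$ be the first vertex of $\partial\La_n$ invaded from $x$, and let $\cA=\{a_x:x\in\La_r\}$. Let $N$ be the number of open clusters of the graph $\La_n$ that meet $\cA$, and let
\[
Z=\Prb\big(\cA\subseteq\cC(q)\mid\cF_n\big).
\]
Note that $\cA$, $N$ and $Z$ are $\cF_n$-measurable.

On $\cG$, Lemma~\ref{Linv} shows that each $a_x$ lies in $\cC(q)$ and is joined to $\La_{3n/4}$ by an open path in $\La_n$. So, on $\cG$, the number $N$ is at most the largest number of vertex-disjoint open paths in $\La_n\setminus\La_{n/2}$ of diameter at least $n/4$. The latter number is independent of $\cF_r$. Since $q$ has scale $r$, (\ref{count}) gives a constant $N_0$ which it exceeds with probability at most $1/8$. As $\cG$ is also independent of $\cF_r$, we have $\Prb(N>N_0\mid\cF_r)\le1/4$ and $\E[1-Z\mid\cF_r]\le1/8$. By Markov's inequality,
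\begin{equation}\label{good}
\Prb\big(Z\ge1/2\text{ and }N\le N_0\mid\cF_r\big)\ge1/2 .
\end{equation}

Next we join up the vertices of $\cA$. Condition on $\cF_n$, suppose that the event in (\ref{good}) holds, and write $\Prb'$ for the conditional law. For now, connections are taken in $\La_{2n}$. Let $a,a'\in\cA$. Each is joined to $\partial\La_{2n}$ with $\Prb'$-probability at least $1/2$.

Let $S'$ be any connected subset of $\La_{2n}$ that contains $a'$ and meets $\partial\La_{2n}$. Corollary~\ref{Cshell}(i) with $\rho=n$ involves only unconditioned edges. So Theorem~\ref{TF}, applied to the sets $\{a\}$, $\partial\La_{2n}$ and $S'$, gives $\Prb'(a\lr S')\ge g_1/6$. This holds for every such $S'$, so a second application, to the sets $\{a'\}$, $\partial\La_{2n}$ and $\{a\}$, gives $\Prb'(a'\lr a)\ge g_1/36$.

Let $\mathcal E$ be the event that $\cA$ lies in a single open cluster of the graph $\La_{2n}$. Taking one vertex of $\cA$ from each of the $N$ clusters and using Harris's inequality, we get
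\begin{equation}\label{joined}
\Prb'\big(\mathcal E,\ \cA\lr\partial\La_{4n}\big)\ge\tfrac12(g_1/36)^{N_0}.
\end{equation}

Now condition on $\cF_{2n}$, suppose that $\mathcal E$ holds, and put
\[
\theta=\Prb(\cA\lr\partial\La_{4n}\mid\cF_{2n}).
\]
The event $\{\La_{2n}\nlr\partial\La_{4n}\}$ is independent of $\cF_{2n}$. So, by (\ref{cover}) and the bound $b_q(r)\ge\delta$,
\[
1-\theta\ge b_q(2n)\ge\delta^{(6A)^3}.
\]
This is condition 2 of Section~2. By the BK inequality, the conditional probability that $\cA$ is joined to $\partial\La_{4n}$ by two open paths sharing no unconditioned edge is at most $\theta^2$. Hence, with conditional probability at least $\theta-\theta^2\ge\delta^{(6A)^3}\theta$, there is an open path from $\cA$ to $\partial\La_{4n}$ but no such pair of paths.

When this happens, contract the open edges of $\La_{2n}$ and apply Menger's theorem. It gives an edge $e$ that lies on every open path from $\cA$ to $\partial\La_{4n}$. Since $\mathcal E$ holds, every $a_x$ is joined to $\partial\La_{4n}$. By Lemma~\ref{Linv} with $T=\partial\La_{4n}$, the invasion tree of $x$, stopped at $\partial\La_{4n}$, contains an open path from $a_x$ to $\partial\La_{4n}$. It therefore contains $e$. This holds for every $x\in\La_r$, and so $\cT(r,4n)$ occurs.

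The $\Prb'$-expectation of $\theta\mathbf 1_{\mathcal E}$ is the left hand side of (\ref{joined}). Together with (\ref{good}), this proves the proposition with $c_0=\frac14(g_1/36)^{N_0}\delta^{(6A)^3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $r_0$ be the least power of two greater than $r$, and let $r_j=(4A)^jr_0$. The event $\cT(r_j,r_{j+1})$ is $\cF_{r_{j+1}}$-measurable, and it implies $\cT(r,R)$ if $r_{j+1}\le R$. By Proposition~\ref{Pneck},
\[
1-\Prb(\cT(r,R))\le(1-c_0)^m\qquad\text{whenever }r_m\le R .
\]
This gives the theorem with $\alpha=-\log(1-c_0)/\log(4A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Given two vertices, choose $r$ so that both lie in $\La_r$, and let $R\to\infty$ in Theorem~\ref{T2}. Almost surely their invasion trees share an edge, so they lie in the same component of the forest. There are only countably many pairs of vertices, and the result follows.
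\end{proof}

\section{Higher Dimensions}

We used Theorem~\ref{TG} only to prove (\ref{bcrit}) and Lemma~\ref{Lglue}. In the rest of the argument the dimension affects only numerical constants, such as the number of quarter-faces and the exponents in the union bounds.

Lemma~\ref{Lglue} requires critical clusters to be large enough to hit an arbitrary path, and this is why we need the one-arm probability to decay more slowly than $1/n$. The numerical estimates in \cite{MM}, combined with the conjectured scaling relations, suggest a one-arm exponent of about $0.96$ in four dimensions and about $1.5$ in five. We therefore expect that the method will apply to $\Z^4$, once an analogue of Theorem~\ref{TG} is available there. In five dimensions the forest is still expected to be a tree, but Lemma~\ref{Lglue} should fail for two straight lines, and a proof would have to use the roughness of open paths. We leave both cases open.

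\end{document}
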